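\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[The Schroeder--Bernstein problem in $L_1$]{The Schroeder--Bernstein problem for complemented subspaces of $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complemented subspace of $L_1[0,1]$ that is isomorphic to its cube but not to its square. Thus two complemented subspaces of $L_1$, each isomorphic to a complemented subspace of the other, need not be isomorphic. More generally, an abelian group embeds in the semigroup of isomorphism classes of complemented subspaces of $L_1$ if and only if its cardinality is at most the continuum. The examples are cut out of $\ell_1$-sums of renormings of one space. We prove that all operators on these sums behave asymptotically like scalar matrices concentrated near the diagonal.
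\end{abstract}
\maketitle

\section{Introduction}

Schauder sums whose external norm admits few operators have been used to control the complemented subspaces of a space and of its powers. Argyros and Raikoftsalis \cite{AR} did this with a Gowers--Maurey norm, and Zisimopoulou \cite{Z} with the Bourgain--Delbaen norm of Argyros and Haydon \cite{AH}. In \cite{Z} an operator between powers of the sum $\mathcal Z_p$ is a scalar matrix plus a horizontally compact operator. The rank of that matrix distinguishes the powers and classifies their complemented subspaces. Direct sums can behave more strangely still. Gowers \cite{G} solved the Schroeder--Bernstein problem with two non-isomorphic spaces complemented in each other, and Gowers and Maurey \cite{GM} constructed spaces whose powers repeat with any given period.

All these norms are made for the purpose, and one may ask whether the same phenomena occur among the complemented subspaces of a classical space. For $L_1=L_1[0,1]$ the evidence pointed the other way. An infinite dimensional complemented subspace of $L_1$ is isomorphic to $\ell_1$ if it has the Radon--Nikod\'ym property \cite{LS}, and to $L_1$ if it contains $L_1$ \cite{ES}. The classical conjecture is that there are no others (see \cite[Chapter 5]{AK}). Even new isomorphism types would not settle our question, since mutually complemented spaces that are isomorphic to their squares are isomorphic \cite{P}. We show that direct sums of complemented subspaces of $L_1$ realize every abelian group that cardinality allows. As in \cite{Z}, we reduce operators on a Schauder sum to scalar matrices. Our external norm is that of $\ell_1$, so the rigidity must come from the summands.

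Section 2 introduces probability measures on a semigroup of infinite words. In Section 3 the words are made to act on a probability space. Section 4 defines the summands $E_{\bk}$, $\bk\in\N^{12}$, which are uniformly isomorphic to uniformly complemented subspaces of $L_1$. Section 5 describes the operators on their $\ell_1$-sums. A first consequence is the following.

\begin{theorem}\label{A}
There is a complemented subspace $X$ of $L_1$ such that $X^k$ is not isomorphic to a complemented subspace of $X^l$ whenever $k>l$.
\end{theorem}

In Section 6 we attach an index to projections on these sums, and in Section 7 we prove the main result.

\begin{theorem}\label{B}
Let $G$ be an abelian group of cardinality at most $\mathfrak c$. There are pairwise non-isomorphic complemented subspaces $X_g$, $g\in G$, of $L_1$ such that
\[X_g\oplus X_h\simeq X_{g+h}\qquad(g,h\in G).\]
In particular each $X_g$ is isomorphic to a complemented subspace of every $X_h$.
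\end{theorem}

Both theorems hold for real and for complex scalars. The bound $\mathfrak c$ is sharp, since there are only $\mathfrak c$ operators on $L_1$. Cyclic groups give the next corollary.

\begin{corollary}
For each $k\ge2$ there is a complemented subspace $X$ of $L_1$ with $X^m\simeq X^n$ if and only if $m\equiv n\pmod k$. There is also one whose powers are pairwise non-isomorphic, although each embeds complementably in every other.
\end{corollary}

We know of no earlier infinite dimensional complemented subspace of $L_1$ that is not isomorphic to its square. Several ingredients have precedents. Sums of mutually distant spaces were used for the square problem by Figiel \cite{F}, and $K$-theory was used for the cube problem in \cite{GM}. Lemma \ref{left} is a normed version of the construction of projective modules from elements with $a_{j+1}a_j=a_j$ \cite{W}. The choice of thresholds in Section 5 follows the strong regularity argument of \cite{AFKS}. The index comes from Voiculescu's almost commuting unitaries \cite{V,L,EL}, and the way we use it is modelled on coarse index theory \cite{HR}.

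\section{The semigroup of words}

\begin{notation}
Scalars are complex unless stated otherwise. We fix $d=12$, $q=48$, $\theta=1-1/q$, $L_0=0$ and $L_n=4^n$ for $n\in\N=\{1,2,\dots\}$. On $\R^d$ we use the coordinatewise order and the $\ell_1$-norm $|\cdot|$. The letter $C$ denotes constants.
\end{notation}

A \emph{letter} is a pair $(j,\xi)\in\N\times\Z/q$, with \emph{level} $j$ and \emph{digit} $\xi$. A \emph{word} is a countable linearly ordered family $s$ of letters, up to order isomorphism, whose \emph{length}
\[|s|=\sum_{a\in s}(2q)^{-\operatorname{level}(a)}\]
is finite. It has at most $(2q)^L|s|$ letters of level at most $L$, and is determined by these finite subwords. The words thus form a standard Borel semigroup $W$, in which $s's$ means $s$ followed by $s'$. We write $M(W)$ for its convolution algebra of measures.

We define a random word with law $\psi_j$. Take an infinite tree with a root of level $j$, in which each vertex of level $l$ has an ordered set of children of level $l+1$. The numbers of children are independent and uniform in $\{1,\dots,q\}$. Order the vertices lexicographically, each before its descendants. For every vertex, of level $l$ say, give its descendants of level $4l$ uniform digits \emph{conditioned to have non-zero sum}. These groups of vertices are disjoint and are treated independently. All remaining digits are independent and uniform. The word obtained has length at most $1$. Its first letter is independent of the rest, so
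\[\psi_j=\psi_j'c_j,\]
where $\psi_j'$ is a probability measure and $c_j$ is uniform on the letters of level $j$.

\begin{lemma}\label{absorb}
$\|\psi_{j+1}\psi_j-\psi_j\|\le1/8$.
\end{lemma}
\begin{proof}
Without the condition at the root the law is $\psi=q^{-1}\sum_{i=1}^q\psi_{j+1}^ic_j$. That condition has probability $\theta$, so $\|\psi-\psi_j\|=2/q$. Also $\|\psi_{j+1}\psi-\psi\|\le2/q$. The total error is at most $6/q$.
\end{proof}

We next define functions that test the conditions on the digits. Let $\chi$ be the indicator of the non-zero elements of $\Z/q$. For $l\in\N$ define a representation $\rho_l$ of $W$ by positive contractions of $\ell_1(\Z/q)$. A letter of level $l$ acts by $v\mapsto\langle\chi,v\rangle\delta_0$, the letter $(4l,\xi)$ acts by translation by $\xi$, and all other letters act trivially. Let $u$ and $u'$ be the uniform probabilities on $\Z/q$ and on its non-zero elements. Put
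\[(v_j^l,\varphi_j^l)=(u',\chi)\ \text{ if }l\ge j,\qquad (v_j^l,\varphi_j^l)=(u,1)\ \text{ if }l<j.\]
Given $n\ge2$, call a word \emph{high} if all its levels exceed $L_{n-1}$. For $j,k>L_{n-1}$ set
\[F_{k,j}(s)=\prod_{l>L_{n-1}}\langle\varphi_k^l,\rho_l(s)v_j^l\rangle\]
if $s$ is high, and $F_{k,j}(s)=0$ otherwise. Every factor lies in $[0,1]$.

\begin{lemma}\label{F}
\begin{enumerate}
\item $F_{k,j}\le\theta^{(j-k)^+}$, and $F_{k,j}(\emptyset)=1$ if $k\ge j$.
\item If $L_{n-1}<j'\le L_n$, then
\[\int F_{k,j}(s_3s_2s_1)\,d\psi_{j'}(s_2)=F_{k,j'}(s_3)F_{j',j}(s_1).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Translations fix $u$, and the first application of $\chi$ to $u$ leaves mass $\theta$. Hence
\begin{equation}\label{loss}
\langle\chi,\rho_l(s)u\rangle\le\theta\quad\text{for every word }s.
\end{equation}
This applies to the factors with $k\le l<j$. The value at $\emptyset$ is immediate.

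For (2), condition on the tree of $s_2$. The operators $\rho_l(s_2)$ are then independent, since $\rho_l(s_2)$ depends only on the digits of level $4l$. Such digits are present, because $4l>L_n$. If $l<j'$ they are unconditioned, and $\rho_l(s_2)$ is a uniform translation. If $l\ge j'$, each subtree rooted at level $l$ applies $\chi$, resets to $0$, and adds a uniform non-zero element. In both cases the mean of $\rho_l(s_2)$ is $v\mapsto\langle\varphi_{j'}^l,v\rangle v_{j'}^l$. Multiplying over $l$ gives (2).
\end{proof}

\section{A rigid action of the words}

A \emph{stage} is a pair $m=(n,i)\in\N\times\{1,\dots,d\}$, and $i$ is its \emph{colour}. We enumerate the stages lexicographically as $1,2,\dots$. For integers $N_m,D_m$ to be chosen, put
\[\Omega_m=\prod_{m'\le m}\{1,\dots,N_{m'}\},\qquad\Omega=\prod_m\{1,\dots,N_m\},\]
and let $\mu$ be the uniform product probability on $\Omega$. Let $\Gamma_m$ be the product of those factors of $\Omega_m$ that have the colour of $m$. Empty products are single points.

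A letter of level $j$ is \emph{labelled} in colour $i$ by giving it a label $\alpha_m\in\{1,\dots,D_m\}$ for every stage $m=(n,i)$ with $L_n\ge j$. For $m=(n,i)$, let $\mathcal A_m$ be the finite set of letters of level at most $L_n$ with their labels up to stage $m$. A letter $a\in\mathcal A_m$ will act on $\Gamma_m=\Gamma_{m-d}\times\{1,\dots,N_m\}$ by
\[a(y,t)=(ay,\sigma_{a,y}t),\]
where $\sigma_{a,y}$ is a permutation. Here $ay$ is the previously defined action, which ignores $\alpha_m$ and is trivial if the level of $a$ exceeds $L_{n-1}$. A labelled word of colour $i$ acts on $\Gamma_m$ through its letters of level at most $L_n$.

From now on words are usually $d$-tuples, with one component of each colour, and the length is the maximum over the components. A labelled word $w$ acts on $\Omega$ as a measure preserving bijection. For $\nu\in M(W^d)$, let $\tilde\nu$ be the measure obtained by adding independent uniform labels. Then
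\[\pi(\nu)f=\int f\circ w^{-1}\,d\tilde\nu(w)\]
defines a contractive representation on $L_1(\mu)$ and on $L_2(\mu)$. We write $\pi(s)=\pi(\delta_s)$, $\psi_{\bj}=\bigotimes_i\psi_{j_i}$ and $c_{\bj}=\bigotimes_ic_{j_i}$. Let $\mathbb E_n^i$ be the operator that averages the coordinates $(n',i)$ with $n'\ge n$.

\begin{proposition}\label{action}
For every decreasing sequence $(\eta_n)$ in $(0,1)$ the action can be chosen with the following properties.
\begin{enumerate}
\item If $s$ is a word in the single colour $i$ whose least level is in $(L_{n-1},L_n]$, then $\|\pi(s)-\mathbb E_n^i\|_{L_2\to L_2}\le\eta_n$.
\item For almost every $x$, the map $w\mapsto wx$ is injective on labelled words.
\item Let $y$ and $a$ be independent, with laws $\mu$ and $\tilde c_{\bj}$. Given these, let $x$ and $x'$ be independent with laws $\beta(y,\cdot)$ and $\beta'(ay,\cdot)$, where $\beta,\beta'$ are Markov kernels on $\Omega$. Suppose the law of $x'$ is absolutely continuous with respect to $\mu$. Then almost surely every $w$ with $x'=wx$ has the form $w''aw'$ with $w'x=y$.
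\end{enumerate}
\end{proposition}
\begin{proof}
At stage $m=(n,i)$ put $\ell=n(2q)^{L_n}$ and $\eta_m'=\eta_n2^{-m}|\Omega_{m-1}|^{-3}$. Fix $D_m\ge6m(2\ell+1)$ with $3D_m^{-1/2}\le\eta_m'$. Choose the $\sigma_{a,y}$ independently and uniformly. We regard $(y,a)\in\Gamma_m\times\mathcal A_m$ as a directed edge from $y$ to $ay$. We claim that the following hold with probability tending to $1$ as $N=N_m\to\infty$.
\begin{enumerate}
\item[(i)] Each average of $\sigma_{a,y}$ over the last label of $a$ has norm at most $\eta_m'$ on the vectors of mean zero.
\item[(ii)] For all but a proportion $2^{-m}$ of the points of $\Gamma_m$, distinct strings of at most $\ell$ letters lead to distinct points.
\item[(iii)] For all maps $f,g:\Gamma_m\to\Gamma_m$, fewer than $6(2\ell+1)|\Gamma_m|$ edges are bad. Here $(y,a)$ is \emph{bad} if $|g^{-1}(g(ay))|\le\sqrt N$ and some directed path of at most $\ell$ edges leads from $f(y)$ to $g(ay)$ without using $(y,a)$.
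\end{enumerate}
By the strong convergence theorem of Bordenave and Collins \cite{BC}, the norm of a sum of $D$ independent random permutation matrices on the vectors of mean zero tends in probability to the norm of a sum of $D$ free Haar unitaries. The latter is $2\sqrt{D-1}$ \cite{AO}. This gives (i). Two distinct fixed words in independent random permutations agree at a given point with probability $o(1)$, which gives (ii).

Suppose (iii) fails, and choose a witnessing path for each bad edge. Join two bad edges if one lies on the witness of the other. This graph has average degree at most $2\ell$. By Tur\'an's theorem there is a set $\mathcal B$ of $t=6|\Gamma_m|$ bad edges whose witnesses all avoid $\mathcal B$. Now fix $f,g,\mathcal B$ and expose all edges outside $\mathcal B$. The end of each edge of $\mathcal B$ must lie in a set of at most $C\sqrt N$ points which is already determined, with $C$ independent of $N$. If $t_\sigma$ edges of $\mathcal B$ belong to the permutation $\sigma$, there are $\prod_\sigma t_\sigma!\ge(N/C)^t$ equally likely completions, by the multinomial theorem. So the probability is at most $(C/\sqrt N)^{6|\Gamma_m|}$. There are at most $(CN^2)^{|\Gamma_m|}$ triples $(f,g,\mathcal B)$, and (iii) follows.

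Fix a choice satisfying (i)--(iii) with $\sqrt{N_m}\ge m^2|\Omega_{m-1}|$. Labelled words preserve the martingale difference spaces of the coordinate filtration, both on $\Omega$ and in each colour. Applying (i) on these spaces gives (1). Statement (2) follows from (ii) and the Borel--Cantelli lemma.

For (3), fix a colour $i$ and a large stage $m$ of that colour. A bar will denote restriction to the stages up to $m$. Let $\mathcal E_m$ be the event that some path of at most $\ell$ edges leads from $\bar x_i$ to $\bar x_i'$ and avoids $(\bar y_i,\bar a_i)$. We show that its probability tends to $0$.

Given $\bar a$, average the action of $a$ over the later labels. By (i), this operator has norm at most $\eta_{m+1}'$ on $L_2(\Omega)\ominus L_2(\Omega_m)$. Replacing $\beta$ and $\beta'$ by their averages over the cells of $\Omega_m$ therefore changes the law of $(\bar x,\bar y,\bar a,\bar x')$ by at most $|\Omega_m|^3\eta_{m+1}'\le2^{-m}$. After this replacement we can write $\bar x_i=f(\bar y)$ and $\bar x_i'=g(\bar a\bar y)$, where $f,g:\Omega_m\to\Gamma_m$ are random maps with independent values, independent of $(\bar y,\bar a)$.

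Let $p_m$ be the law of $\bar x_i'$. By absolute continuity, $p_m(\bar x_i')\le m/|\Gamma_m|$ with probability tending to $1$. Given $\bar a\bar y$ and such a value $v=g(\bar a\bar y)$, the expected size of $g^{-1}(v)$ is at most $1+m|\Omega_{m-1}|$. So this size is at most $\sqrt{N_m}$ with probability tending to $1$. Now fix $f$, $g$ and the other colours of $(\bar y,\bar a)$, and apply (iii) to the resulting maps on $\Gamma_m$. Each edge has probability at most $(|\Gamma_m|D_m)^{-1}$, so the bad edges have probability at most $1/m$. Thus $\Pr(\mathcal E_m)\to0$.

Almost surely $\mathcal E_m$ fails for infinitely many $m$ of colour $i$. If $x'=wx$, the truncation of $w_i$ then uses the edge $(\bar y_i,\bar a_i)$ for infinitely many $m$. Since $w_i$ has only finitely many letters of level $j_i$, one of them serves infinitely often. That letter is $a_i$, and the part of $w_i$ preceding it takes $x_i$ to $y_i$.
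\end{proof}

Recall that an operator $T$ on $L_1(\mu)$ has an essentially unique kernel of measures $T(x,\cdot)$, with $(Tf)\mu=\int f(x)T(x,\cdot)\,d\mu(x)$ (cf.\ \cite{K}). Its norm is $\operatorname{ess\,sup}\|T(x,\cdot)\|$, its modulus $|T|$ has kernel $|T(x,\cdot)|$, and kernels compose in the usual way. By Proposition \ref{action}(2) and the Lusin--Souslin theorem, the restriction of $T(x,\cdot)$ to the points $wx$ defines a kernel $\tilde T(x,dw)$ on labelled words. Note that $\widetilde{\pi(\nu)}=\tilde\nu$. We write $\tilde A*\tilde B$ for the image of $\tilde B(x,dw)\tilde A(wx,dw')$ under concatenation.

\begin{corollary}\label{rigid}
Let $V=A\pi(c_{\bj})$ for some operator $A$. Then $\tilde V$ is carried by words whose $i$-th component begins with a letter of level $j_i$, for each $i$. Moreover $\widetilde{VB}=\tilde V*\tilde B$ for every operator $B$.
\end{corollary}
\begin{proof}
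Consider the measure $\mu(dx)|B|(x,dy)\tilde c_{\bj}(da)|A|(ay,dx')$. Disintegrating the first two factors over $y$ and normalizing the kernels shows that it is absolutely continuous with respect to a law as in Proposition \ref{action}(3). Hence $\widetilde{VB}=\tilde A*\tilde c_{\bj}*\tilde B$. Compare this with the case $B=I$.
\end{proof}

\section{The spaces $E_{\bk}$ and their $\ell_1$-sums}

For $k\in\N$, consider the Banach algebra of matrices $(\nu_{j'j})_{j',j\ge k}$ over $M(W)$ with norm $\sup_j\sum_{j'}2^{j'-j}\|\nu_{j'j}\|$. Let $S$ and $S'$ be the forward and backward shifts, of norms $2$ and $1/2$. Put $D=\operatorname{diag}(\psi_j)$ and $\Psi=SD$.

\begin{lemma}\label{left}
The matrix $1-\Psi$ has a left inverse $J_k$ with $\|J_k\|\le6$.
\end{lemma}
\begin{proof}
By Lemma \ref{absorb}, $S'D\Psi=D+\Delta$ with $\|\Delta\|\le1/8$. The matrix $J=1-S(1-S')^{-1}S'D$ has norm at most $3$, and
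\[J(1-\Psi)=1-\Psi+S(1-S')^{-1}\big((1-S')D+\Delta\big)=1+S(1-S')^{-1}\Delta.\]
The last term has norm at most $1/2$.
\end{proof}

Thus $\Pi_k=1-(1-\Psi)J_k$ is an idempotent of norm at most $19$. It does not depend on the action.

For $\bk\in\N^d$, let $Y_{\bk}$ be the space of families $(f_{\bj})_{\bj\ge\bk}$ in $L_1(\mu)$ with norm $\sum2^{|\bj|}\|f_{\bj}\|$. Let $\Psi_i$ be the operator given by $\Psi$, acting on the $i$-th index and, through $\pi$, in colour $i$. In the same way the $\Pi_{k_i}$ give $d$ commuting projections. Their product $\Pi_{\bk}$ has kernel $\sum_i(1-\Psi_i)Y_{\bk}$. We define
\[E_{\bk}=Y_{\bk}\Big/\sum_i(1-\Psi_i)Y_{\bk}.\]
The inclusion $Y_{\bk+e_i}\to Y_{\bk}$ and the map $\Psi_i:Y_{\bk}\to Y_{\bk+e_i}$ induce mutually inverse maps of the quotients. So the inclusions identify all the $E_{\bk}$ with one vector space $E$, and their norms satisfy
\begin{equation}\label{near}
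\|x\|_{\bk'}\le2^{|\bk-\bk'|}\|x\|_{\bk}.
\end{equation}

\begin{definition}
A \emph{configuration} is a countable set $\Lambda$ with \emph{positions} $\bk(\lambda)\in\N^d$ such that, for all large $j$, at most $2^{2^j}$ elements have position in $[1,j]^d$. We put
\[Z_\Lambda=\Big(\sum_{\lambda\in\Lambda}\oplus E_{\bk(\lambda)}\Big)_1,\qquad \mathcal Y=\Big(\sum_{\lambda\in\Lambda}\oplus Y_{\bk(\lambda)}\Big)_1.\]
A scalar matrix $p$ on $\Lambda$ is \emph{tame} if $\sup_\lambda\sum_{\lambda'}2^{|\bk(\lambda)-\bk(\lambda')|}|p_{\lambda'\lambda}|<\infty$ and its off-diagonal entries vanish unless both positions lie in the same cube $Q_n=[3L_n/8,5L_n/8]^d$.
\end{definition}

The space $\mathcal Y$ is isometric to $L_1$. The projections $\Pi_{\bk}$ give a right inverse $\mathsf s$ of the quotient map $\mathsf q:\mathcal Y\to Z_\Lambda$, of norm at most $19^d$. Hence \emph{$Z_\Lambda$ is isomorphic to a complemented subspace of $L_1$}. By \eqref{near}, tame matrices act boundedly on $Z_\Lambda$.

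We call $U=\mathsf sT\mathsf q$ the \emph{lift} of an operator $T$ on $Z_\Lambda$. Lifting is multiplicative, and $U\Psi_i=U$ for all $i$. The lift of a tame matrix has blocks
\begin{equation}\label{lift}
p_{\lambda'\lambda}\,\Pi_{\bk'}\prod_i\Psi_i^{(k_i'-k_i)^+},\qquad\bk=\bk(\lambda),\quad\bk'=\bk(\lambda').
\end{equation}

\section{Bounded linear operators on $Z_\Lambda$}

Put $\vartheta=\theta^{1/(16d)}$. Let $\Lambda_n$ be the set of elements with position in $[1,L_n]^d$. For $\lambda\in\Lambda_n$, let $\bk^n(\lambda)$ have coordinates $\max\{k_i(\lambda),L_{n-1}+1\}$. Let $\mathcal H_n$ be $\ell_1(\Lambda_n)$ with weights $(2\vartheta)^{|\bk^n(\lambda)|}$.

We denote by $\mathcal C$ the continuous functions on $\R^d$ that vanish outside $[3/8,5/8]^d$. For $h\in\mathcal C$, let $\omega_h$ be its modulus of continuity and let $h_n$ be the diagonal operator on $\mathcal H_n$ with entries $h(\bk(\lambda)/L_n)$. For $n\ge2$ these equal $h(\bk^n(\lambda)/L_n)$.

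\begin{theorem}\label{operators}
The sequence $(\eta_n)$ can be chosen so that the following holds. For every configuration $\Lambda$ and every finite set $\mathcal T$ of operators on $Z_\Lambda$ there are a constant $C$ and, for all large $n$, operators $\hat T$ on $\mathcal H_n$, $T\in\mathcal T$, of norm at most $C$, such that for every $h\in\mathcal C$ each of the following has norm at most $C\omega_h(1/L_n)$:
\begin{enumerate}
\item $h_n\hat T-\hat Th_n$, for $T\in\mathcal T$;
\item $h_n(\widehat{ST}-\hat S\hat T)$, whenever $S,T,ST\in\mathcal T$;
\item $h_n(\hat p-p)$, for every tame $p\in\mathcal T$.
\end{enumerate}
\end{theorem}

The matrices are obtained by integrating the functions $F$ against the kernels of the lifts. To make this multiplicative, we first discard the parts of the kernels that concentrate on few starting points and labels.

\subsection{The choice of $(\eta_n)$}
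Put $A_n=2^{2^{2L_n}}$ and $\delta_n=2^{-A_n}$. Consider the entries of the identity, of the $\Psi_i$, and of the matrices multiplying $p_{\lambda'\lambda}$ in \eqref{lift}, with all indices in $[1,L_n+1]^d$. These are finitely many measures $\nu\in M(W^d)$, independent of the action. Choose an integer $R_0\ge2A_n$ such that all of them satisfy
\begin{equation}\label{R0}
\|\nu\|/R_0+|\nu|\{|s|>R_0\}\le\delta_n.
\end{equation}
Let $\Phi(R)=4^R$, and let $\Phi_1(R)$ be the result of applying $\Phi$ to $R$ a total of $R$ times. Choose an increasing sequence $R_n^*$ at least as large as the $(A_n/\delta_n)$-th iterate of $\Phi_1$ at $R_0$. We set $\eta_n=16^{-R_n^*}$ and fix the action given by Proposition \ref{action}.

\subsection{Truncation of the kernels}
Let $\mathcal F$ consist of the lifts of the members of $\mathcal T$, the identity of $\mathcal Y$, and the $\Psi_i$. The coordinates of $\mathcal Y$ are indexed by the pairs $b=(\lambda,\bj)$ with $\bj\ge\bk(\lambda)$. We write $\bj_b=\bj$, $|b|=|\bj|$ and $b^+=(\lambda,\bj+(1,\dots,1))$. The entries of an operator $U$ on $\mathcal Y$ satisfy
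\begin{equation}\label{column}
\sum_b2^{|b|}\|U_{ba}(x,\cdot)\|\le\|U\|2^{|a|}\quad\text{almost everywhere.}
\end{equation}

Fix a large $n$, and put $I_n=\{b:\bj_b\in(L_{n-1},L_n]^d\}$. Fix any values of the coordinates $(n',i)$ with $n'<n$, and let $\mu_n$ be $\mu$ conditioned on this cell. High words preserve $\mu_n$. A \emph{path} is now a pair $(x,w)$ with $x$ in the cell and $w$ a high labelled word. For an operator $T$ on $L_1(\mu)$, let $T^\circ$ be the measure $\mu_n(dx)\tilde T(x,dw)$ restricted to paths. For an unlabelled high word $s$, put $\mu_s=\mu_n\otimes\tilde\delta_s$.

Let $\mathfrak m$ be the sum of the $|U_{ba}^\circ|$ over $U\in\mathcal F$ and $\bj_a,\bj_b\in[1,L_n+1]^d$. For large $n$, the number $A_n$ exceeds the number of these indices, the mass of $\mathfrak m$, and all quantities of the form $C^{L_n}$ that occur below. We write $\approx$ for equality up to $O(A_n^C\delta_n)$, in total variation in the case of measures.

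Let $\tau$ be the marginal of $\mathfrak m$ on unlabelled words. Let $f$ be the density of $\mathfrak m$ with respect to $\mu_n\otimes\tilde\tau$, set equal to $\infty$ on a null set carrying the singular part. After changing $f$ over a $\tau$-null set of words, we have
\begin{equation}\label{markov}
\mu_s\{f>R\}\le1/R\quad\text{for all }s\text{ and }R.
\end{equation}
Put $\kappa(x,w)=\max\{|w|,f(x,w)\}$. There are integers $R_0\le R_1\le R_2$, with $R_3=4^{R_2}\le R_n^*$, such that
\begin{equation}\label{gap}
\mathfrak m\{R_1<\kappa\le R_3\}\le\delta_n,\qquad\mathfrak m\{R_2<\kappa\le R_3\}\le\delta_n/R_1.
\end{equation}
Indeed, one of the first $A_n/\delta_n$ intervals between iterates of $\Phi_1$ carries mass at most $\delta_n$. If it is $(R_1,\Phi_1(R_1)]$, it splits into $R_1$ intervals of the form $(R,4^R]$, and we take the lightest.

Let $U_{ba}^{R}$ be the restriction of $U_{ba}^\circ$ to $\{\kappa\le R\}$. For the entries occurring in $\mathfrak m$, its variation is dominated by $R\,\mu_n\otimes\tilde\tau$. For $a,b\in I_n$ define
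\[F_{ba}(s)=\prod_{i=1}^dF_{(\bj_b)_i,(\bj_a)_i}(s_i),\qquad\Theta(U)_{ba}=\int F_{ba}\,dU_{ba}^{R_1}.\]
We let these matrices act on $\ell_1(I_n)$ with weights $(2\vartheta)^{|b|}$. Since $\theta\le\vartheta^2$, Lemma \ref{F}(1) and \eqref{column} give
\begin{equation}\label{decay}
\sum_b\vartheta^{-|\bj_b-\bj_a|}\,|\Theta(U)_{ba}|\,(2\vartheta)^{|b|}\le\|U\|(2\vartheta)^{|a|}.
\end{equation}
If $U_{ba}=z\pi(\nu)$, with $\nu$ as in \eqref{R0} and $|z|\le C$, then \eqref{markov} gives
\begin{equation}\label{const}
\Theta(U)_{ba}\approx z\int F_{ba}\,d\nu.
\end{equation}
Let $P_0$ be the projection of $\ell_1(I_n)$ onto the coordinates with $\bj_b\in[1,7L_n/8]^d$.

\begin{lemma}\label{mult}
If $U,V,VU\in\mathcal F$ and $V$ is a lift, then
\[\|P_0(\Theta(VU)-\Theta(V)\Theta(U))\|\le C\theta^{L_n/16}.\]
\end{lemma}
\begin{proof}
Fix $a,c\in I_n$. We have $V_{cb}=V_{cb^+}\pi(\psi_{\bj_b})$ for every $b$. By Corollary \ref{rigid}, $(VU)_{ca}^\circ=\sum_b\zeta_b$, where $\zeta_b$ is the image of
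\[\mu_n(dx)\,\tilde U_{ba}(x,dw_1)\,\tilde\psi_{\bj_b}(dw_2)\,\tilde V_{cb^+}(z,dw_3),\qquad y=w_1x,\quad z=w_2y,\]
under passage to $(x,w_3w_2w_1)$, all three words being high. Only those $b$ occur for which every coordinate of $\bj_b$ exceeds $L_{n-1}$. Call such a $b$ \emph{far} if $b\notin I_n$.

\emph{Step 1: removal of the concentrated parts.} For $b\in I_n$, let $\zeta_b'$ be the part of $\zeta_b$ coming from $\kappa(x,w_1)\le R_1$ and $\kappa(z,w_3)\le R_2$. Put $R=R_2^5$ and
\[\zeta=(VU)_{ca}^{R_1}-\sum_{b\in I_n}\zeta_b'.\]
The measure $\zeta$ is carried by $\{|w|\le R\}$. Also $|\zeta|\le\mu_n\otimes\tilde\nu$, where $\nu=R_1\tau+R_1R_2\sum_{b\in I_n}\tau\psi_{\bj_b}\tau$ has mass at most $R$.

An \emph{$L$-cut} is a factorization $w=w''w'$ in which every component of $w''$ begins with a letter of level at most $L$. A word of length at most $R$ has at most $((2q)^LR)^d$ such cuts. Let $G$ be the density of $y$ with respect to $\mu_n$ under $\sum_b|U_{ba}^\circ|$, so that $\int G\,d\mu_n\le A_n$. Let $\mathcal S$ be the set of paths $(x,w)$ such that:
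\begin{itemize}
\item $|w|\le R$ and $f(x,w)\le R_3$;
\item $f(x,w')\le R_3$ and $f(w'x,w'')\le R_3$ for every $(L_n+1)$-cut;
\item $G(w'x)\le\eta_{n'}^{-1/2}$ for every $n'>n$ and every $L_{n'}$-cut.
\end{itemize}
Labelled high words preserve $\mu_n$. So \eqref{markov} and Markov's inequality give, for $|s|\le R$,
\[\mu_s(\mathcal S^c)\le3A_nR^d/R_3+\sum_{n'>n}A_{n'}^2R^d\eta_{n'}^{1/2}\le C\delta_n/R.\]
Hence $\zeta\approx1_{\mathcal S}\zeta$.

Let $b\in I_n$. By Corollary \ref{rigid}, the cuts before and after $w_2$ are $(L_n+1)$-cuts. On $\mathcal S$ we therefore have $\kappa(x,w_1)\le R_3$ and $\kappa(z,w_3)\le R_3$. By \eqref{gap}, the part with $\kappa(x,w_1)>R_1$ has mass at most $A_n\delta_n$. On the part with $\kappa(x,w_1)\le R_1$, the distribution of $z$ is dominated by $R_1A_n\mu_n$. There the condition $\kappa(z,w_3)>R_2$ also accounts for mass at most $A_n\delta_n$. Thus $1_{\mathcal S}\zeta_b\approx1_{\mathcal S}\zeta_b'$. Likewise $1_{\mathcal S}(VU)_{ca}^\circ\approx1_{\mathcal S}(VU)_{ca}^{R_1}$. We conclude that
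\begin{equation}\label{split}
(VU)_{ca}^{R_1}\approx\sum_{b\in I_n}\zeta_b'+\sum_{b\text{ far}}1_{\mathcal S}\zeta_b.
\end{equation}

\emph{Step 2: the terms with $b\in I_n$.} Integrating out the labels, we obtain functions with $|u_s|\le R_1$ and $|v_s|\le R_2$ such that
\[\int F_{ca}\,d\zeta_b'=\iiint F_{ca}(s_3s_2s_1)\Big(\int v_{s_3}\,\pi(s_2)u_{s_1}\,d\mu_n\Big)d\tau(s_1)\,d\psi_{\bj_b}(s_2)\,d\tau(s_3).\]
Here $u_s$ is the density of the end point for $U_{ba}^{R_1}$, and $v_s$ is that of the starting point for $V_{cb^+}^{R_2}$. By Proposition \ref{action}(1), the inner integral is within $d\eta_nR_1R_2$ of the product of the two means. Lemma \ref{F}(2) now gives
\[\int F_{ca}\,d\zeta_b'\approx\Theta'_{cb}\Theta(U)_{ba},\qquad\text{where }\Theta'_{cb}=\int F_{cb}\,dV_{cb^+}^{R_2}.\]

\emph{Step 3: the far terms.} Let $j$ be the largest coordinate of $\bj_b$, let $i$ be its colour, and let $L_{n'-1}<j\le L_{n'}$. Thus $n'>n$. Put $K=L_n/8$ and consider the $K$ representations $\rho_l$, $j-K\le l<j$, in colour $i$. They satisfy $7L_n/8<l<j\le4l$.

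In this step $c$ ranges over the coordinates kept by $P_0$. We bound $F_{ca}$ by its $K$ factors with these $l$, in each of which the functional is $\chi$. On $\Sigma=(\Z/q)^K$, the word $w_1$ turns the initial vectors into a subprobability $\varrho(w_1,\cdot)$. The word $w_2$, with underlying word $s_2$, translates by an element $\xi(s_2)$. This element is uniform in $\Sigma$ and depends only on the $i$-th component of $s_2$. Put
\[H(z,\sigma)=\sum_c2^{|c|}\int\prod_l\langle\chi,\rho_l((w_3)_i)\delta_{\sigma_l}\rangle\,|\tilde V_{cb^+}|(z,dw_3).\]
By \eqref{column}, $H\le\|V\|2^{|b^+|}$. By \eqref{loss}, the mean of $H(z,\cdot)$ over $\Sigma$ is at most $\theta^K\|V\|2^{|b^+|}$.

Let $G_\sigma$ be the density of $y$ under $\varrho(w_1,\sigma)|U_{ba}^\circ|$, multiplied by the indicator of $\{G\le\eta_{n'}^{-1/2}\}$. The cut before $w_2$ is an $L_{n'}$-cut, so
\[\sum_c2^{|c|}\int_{\mathcal S}F_{ca}\,d|\zeta_b|\le\sum_{\sigma\in\Sigma}\iint H(z,\sigma+\xi(s_2))\,(\pi(s_2)G_\sigma)(z)\,d\mu_n(z)\,d\psi_{\bj_b}(s_2).\]
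Replace the factor of colour $i$ in $\pi(s_2)$ by $\mathbb E_{n'}^i$. Since $G_\sigma\le\eta_{n'}^{-1/2}$, the error is at most $A_{n'}^2\eta_{n'}^{1/2}$. The $i$-th component of $s_2$ now occurs only through $\xi(s_2)$. Averaging over it bounds the expression by
\[\theta^K\|V\|2^{|b|+d}\|U_{ba}^\circ\|+A_{n'}^2\eta_{n'}^{1/2}.\]
At most $A_{n'}$ indices $b$ belong to each $n'$. By \eqref{column}, the sum over all far $b$ is at most $C\theta^K2^{|a|}$.

Together with \eqref{split} and Step 2, this shows that $P_0(\Theta(VU)-\Theta'\Theta(U))$ has norm at most $C\theta^{L_n/8}$ for the weights $2^{|b|}$. Passing to the weights $(2\vartheta)^{|b|}$ costs at most $\vartheta^{-dL_n}=\theta^{-L_n/16}$. Finally $\Theta(I)\approx I$ by \eqref{const}. So the case $U=I$ allows us to replace $P_0\Theta'$ by $P_0\Theta(V)$.
\end{proof}

\subsection{The scalar matrices}
\begin{proof}[Proof of Theorem \ref{operators}]
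Define contractions $\iota:\mathcal H_n\to\ell_1(I_n)$ and $\e:\ell_1(I_n)\to\mathcal H_n$ by $\iota e_\lambda=e_{\lambda,\bk^n(\lambda)}$ and $\e e_{\lambda,\bj}=e_\lambda$. If $U$ is the lift of $T$, put $\hat T=\e\Theta(U)\iota$. Since $2\vartheta^2\ge1$, the map $\e$ multiplies the norm of $e_{\lambda,\bj}$ by at most $\vartheta^{|\bj-\bk^n(\lambda)|}$. So $\hat T$ inherits the exponential decay \eqref{decay} with respect to the positions $\bk^n$. This gives the norm bound and (1).

As $\|h\|_\infty\le L_n\omega_h(1/L_n)$, for (2) and (3) we may ignore errors that are exponentially small in $L_n$. Up to such errors, $h_n\e=h_n\e P_0$. Lemma \ref{F} shows that in each colour
\begin{equation}\label{shift}
\int F_{j+1,k}\,d(\psi_j\nu)=\int F_{j,k}\,d\nu\qquad(L_{n-1}<j\le L_n).
\end{equation}
By \eqref{const}, $\Theta(\Psi_i)e_{\lambda,\bj}\approx e_{\lambda,\bj+e_i}$ whenever both indices are in $I_n$. Let $V$ be the lift of $S$. Lemma \ref{mult} applied to $V\Psi_i=V$ gives
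\[\|P_0\Theta(V)(e_{\lambda,\bj}-e_{\lambda,\bj+e_i})\|\le C\theta^{L_n/16}(2\vartheta)^{|\bj|}.\]
Sum this along an increasing lattice path from $\bk^n(\lambda)$. The weights grow geometrically, so $\|P_0\Theta(V)(1-\iota\e)\|\le C\theta^{L_n/16}$. Now (2) follows from Lemma \ref{mult}.

For (3), only entries with both positions $\bk,\bk'$ in $Q_n$ matter. By \eqref{lift} and \eqref{const}, $\hat p_{\lambda'\lambda}\approx p_{\lambda'\lambda}\prod_i\mathsf e_i(\Pi_{k_i'}\nu^i)$. Here $\nu^i$ is column $k_i$ of $\Psi^{(k_i'-k_i)^+}$, and
\[\mathsf e_i(\nu)=\sum_{L_{n-1}<j\le L_n}\int F_{j,k_i}\,d\nu_j.\]
By \eqref{shift}, $\mathsf e_i(\nu^i)=1$, while $\mathsf e_i((1-\Psi)J_{k_i'}\nu^i)$ telescopes to its term at $j=L_n$. That term is at most $6\cdot2^{-3L_n/8}$ in modulus. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $X=(\sum_n\oplus E_{(L_n/2,\dots,L_n/2)})_1$ and write $X^k=Z_\Lambda$. If the assertion fails, then $I=SpT$, where $p$ is the projection onto $l$ of the $k$ copies. Take $h\in\mathcal C$ equal to $1$ at the centre of the cube. Then $h_n$ is a projection of rank $k$. Theorem \ref{operators} gives $\|h_n-\hat Sh_np\hat T\|\to0$, which is impossible since $h_np$ has rank $l$. As a real space, $X$ is isomorphic to a complemented subspace of real $L_1$ and has complexification $X^2$. The real case follows.
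\end{proof}

\section{An index for tame projections}

Choose a real analytic map $b$ from $\T^4=\R^4/\Z^4$ to the orthogonal projections of some rank $r_0$ in $M_r(\mathbb C)$, such that the Chern character of $\beta=[b]-r_0\in K^0(\T^4)$ is a generator of $H^4(\T^4;\Z)$. For this, pull back the Bott class of $S^4$, approximate by a trigonometric polynomial, and apply functional calculus. The Fourier coefficients $\hat b(z)$ decay exponentially. Recall that the Chern character is injective on tori.

For a finite quotient $G$ of $\Z^4$, with translations $\tau_z$, the matrix $p_G=\sum_z\hat b(z)\otimes\tau_z$ is an orthogonal projection on $\mathbb C^r\otimes\mathbb C^G$. For $G=(\Z/R)^4$, let $b_R$ be multiplication by $b(x/R)$, acting on a further copy of $\mathbb C^r$. Then $\|[b_R,p_G]\|\to0$ as $R\to\infty$.

\begin{lemma}\label{bott}
For large $R$, the number of eigenvalues of $b_Rp_G$ near $1$ is $r_0\rank p_G\pm1$. The same holds, with the same sign, for the entrywise conjugate $\bar p_G$.
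\end{lemma}
\begin{proof}
The four basic translations and the four multiplications by $e^{2\pi ix_j/R}$ commute asymptotically. They define a homomorphism $C(\T^8)\to\prod M_{R^4}/\bigoplus M_{R^4}$. Taking ranks gives a homomorphism $K^0(\T^8)\to\prod\Z/\bigoplus\Z$. We must evaluate it at $[b]\times\beta=\beta\times\beta+r_0(1\times\beta)$. The second term gives $0$, since $b_R$ has rank $r_0R^4$.

By its Chern character, $\beta\times\beta$ is up to sign the external product of four Bott classes of $\T^2$, one for each pair of a translation and a multiplication. By Loring's theorem \cite{L} (see also \cite{EL}), the cyclic shift and the diagonal matrix of $R$-th roots of unity assign the value $\pm1$ to the Bott class of $\T^2$ for large $R$. Ranks multiply under tensor products, which proves the first claim. The matrix $\bar p_G$ corresponds to the symbol $\overline{b(-x)}$. This has the same class, since conjugation preserves the Chern character in degree $4$ and $x\mapsto-x$ preserves the orientation of $\T^4$.
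\end{proof}

Let $e(t)=(\cos2\pi t,\sin2\pi t)$. Fix an affine embedding $\Xi$ of $\R^{11}$ onto the hyperplane $\sum y_i=6$ in $\R^{12}$, with $\Xi(0)=(\frac12,\dots,\frac12)$ and $\Xi([-1,1]^{11})\subset[\frac7{16},\frac9{16}]^{12}$. For $M\in\N$, $x\in\R^4/(M\Z\times\Z^3)$ and $0\le u\le1$, put
\[\phi_M(x,u)=\Xi\big(u,\ ue(x_1),\dots,ue(x_4),\ u(1-u)e(x_1/M)\big).\]
These maps are Lipschitz uniformly in $M$. The image $K_M$ is the mapping cone of the $M$-fold covering $\varpi:\R^4/(M\Z\times\Z^3)\to\T^4$. Its base, $u=1$, is $\T^4$. Its apex, $u=0$, is its only point on the diagonal of $\R^{12}$.

Consider on $\T^4$ the family of loops $\gamma_t=e^{2\pi itb}\oplus e^{-2\pi it}1_{r_0}$, $0\le t\le1$.

\begin{lemma}\label{family}
There are $N=N(M)$ and a continuous path $g_t\in1+M_{MN}(\mathcal C)$ with $g_0=1$ and $g_1=(g')^{\oplus M}$ for some $g'\in1+M_N(\mathcal C)$. Moreover $g_t$ is unitary on $K_M$, equals $1$ on the diagonal, and equals $\gamma_t\oplus1$ on the base. The entries of $g_t-1$ are bounded by $2$.
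\end{lemma}
\begin{proof}
The class $\varpi^*\beta$ is divisible by $M$. The assignment of $e^{2\pi itb}$ to a projection $b$ induces a homomorphism from $K^0$ to stable homotopy classes of families of unitary loops based at $1$. So $(\gamma\circ\varpi)\oplus1$ is homotopic to $(\gamma')^{\oplus M}$ for some such family $\gamma'$. Use this homotopy on $\frac12\le u\le1$, and use $(\gamma'_{2ut})^{\oplus M}$ on $0\le u\le\frac12$. Put $g_t=1$ on the diagonal and outside $(\frac38,\frac58)^d$. Now extend $g-1$ by Dugundji's theorem, as a function with values in the Banach space of matrix paths satisfying the two linear end conditions.
\end{proof}

Let $\mathcal L$ be a bounded linear map from $\mathcal C$ to the operators on a finite dimensional space, applied entrywise to matrices. Call it \emph{admissible} if all the operators $1+\mathcal L(g_t-1)$ are invertible. In that case let $\ell(t)$ be the continuous logarithm of their determinant with $\ell(0)=0$. Let $\ell'$ be any logarithm of $\det(1+\mathcal L(g'-1))$, and put
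\[\ind_M\mathcal L=\frac{\ell(1)-M\ell'}{2\pi i}\in\Z/M.\]
This is well defined, additive under direct sums, and constant along continuous paths of admissible maps.

Put $R=L_n^2$ and $\mathbf a_n(x,u)=\lfloor L_n\phi_M(x/R,u)\rfloor$ for $x\in\Z^4$, with coordinatewise integer parts. Let $\omega^M$ be the supremum of the moduli of continuity of the entries of the $g_t$. For fixed $M$ and all large $n$, the following hold.
\begin{enumerate}
\item[(a)] Evaluation at a point within $d/L_n$ of $K_M$ or of the diagonal is admissible and has index $0$.
\item[(b)] For $G=(\Z/R)^4$, the map $h\mapsto\operatorname{diag}\big(h(\mathbf a_n(x,1)/L_n)\big)\,p_G$ and its analogue for $\bar p_G$ are admissible and have the same index $\pm1$.
\item[(c)] $M\le n$ and $(MN)^3\omega^M(1/L_n)\le1/M$.
\end{enumerate}
For (a), move the point to the apex. For (b), note that $g_t$ is unitary on the base and almost commutes with $p_G$ there. So the relevant inverses are bounded in the Euclidean norm, and we may remove the integer parts. The index is then the winding number of $\det(1+(\gamma_t(x/R)-1)p_G)$, which is given by Lemma \ref{bott}.

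We fix factorials $M_n=j_n!$, $n\ge n_0$, with $j_n\to\infty$ so slowly that (a)--(c) hold for $M=M_n$. From now on $\mathbf a_n$ refers to $M=M_n$. For a tame idempotent $p$, let $\ind_n(p)\in\Z/M_n$ be the index of $h\mapsto h_np$ on $\mathcal H_n$.

\begin{proposition}\label{invariant}
Suppose that, for all large $n$ and all positions $\bk(\lambda)\in Q_n$, the point $\bk(\lambda)/L_n$ is within $d/L_n$ of $K_{M_n}$ or of the diagonal. If two tame idempotents $p,p'$ have isomorphic ranges in $Z_\Lambda$, then $\ind_n(p)$ and $\ind_n(p')$ are defined and equal for all large $n$.
\end{proposition}
\begin{proof}
Write $M=M_n$ and $\omega=\omega^M(1/L_n)$. Put $A=(g_t-1)_n$ and $A'=(g_t^*-1)_n$, acting on $\ell_1^{MN}(\mathcal H_n)$. Then
\[(1+A'p)(1+Ap)=1+(A'+A+A'A)p+A'[p,A]p=1+O((MN)^2\omega),\]
because $p$ is tame and $g_t$ is unitary on $K_M$ and on the diagonal. By (c), $1+Ap$ is invertible, with inverse of norm $O(MN)$. The same holds for $p'$. So perturbing either map by $O(\omega_h(1/L_n))$ does not change its index.

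Write $p=ST$ and $p'=TS$. By Theorem \ref{operators}, the map $h\mapsto h_n\hat S\hat T$ is such a perturbation of $h\mapsto h_np$, and $h\mapsto\hat Th_n\hat S$ is one of $h\mapsto h_np'$. These two perturbed maps have the same index, since $\det(1+BB')=\det(1+B'B)$.
\end{proof}

\section{Complemented subspaces of $L_1$}

The set $S_n=\lfloor L_nK_{M_n}\rfloor\subset Q_n$ contains $(L_n/2,\dots,L_n/2)$ and is connected by steps of supremum norm at most $1$. Let $(\bk_t)_{t\ge0}$ be a walk with such steps which starts at $(1,\dots,1)$ and climbs the diagonal. On reaching $(L_n/2,\dots,L_n/2)$, $n\ge n_0$, it makes a tour of $S_n$ in at most $2L_n^d$ steps before continuing. We define
\[Z=\Big(\sum_{t\ge0}\oplus\,\ell_1^{2^t}(E_{\bk_t})\Big)_1.\]
This comes from a configuration, since $\bk_t\in[1,j]^d$ implies $t\le Cj^d$.

\begin{lemma}\label{swindle}
Let $p_t$ be idempotent scalar matrices of size $N_t\le C2^t$, uniformly bounded on $\ell_1^{N_t}$. Put $V_{t,s}=p_t\,\ell_1^{N_t}(E_{\bk_s})$ and $V=(\sum_t\oplus V_{t,t})_1$. Then $Z\oplus V\simeq Z$. In particular $Z\simeq Z^2$.
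\end{lemma}
\begin{proof}
Let $V'=(\sum_{s\ge t}\oplus V_{t,s})_1$. By \eqref{near}, shifting $s$ by one gives $V'\simeq V\oplus V'$. Since $\sum_{t\le s}N_t\le2C2^s$, shifting $s$ by a fixed amount embeds $V'$ complementably in $Z$.
\end{proof}

For $n\ge n_0$ put $G=(\Z/R)^4$ and $\tilde G=\Z/M_nR\times(\Z/R)^3$, where $R=L_n^2$. We have
\[|\mathbf a_n(x+z,u)-\mathbf a_n(x,u)|\le d+C|z|/L_n.\]
The coefficients $\hat b(z)$ decay exponentially. So, after increasing $n_0$, the matrix $p_G$ with positions $\mathbf a_n(x,1)$ and the matrices $p_{\tilde G}$ with positions $\mathbf a_n(x,u)$ are tame, uniformly in $n$ and $u$. Let
\[B_n=p_G\Big(\sum_{x\in G}\oplus\,\ell_1^r(E_{\mathbf a_n(x,1)})\Big)_1.\]

\begin{lemma}\label{torsion}
We have $Z\oplus B_n\simeq Z$ for each $n$. For every set $A$ of integers $n\ge n_0$,
\[Z\oplus\Big(\sum_{n\in A}\oplus\,\ell_1^{M_n}(B_n)\Big)_1\simeq Z.\]
\end{lemma}
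\begin{proof}
Each $B_n$ is isomorphic to a finite power of $E$, so the first claim follows from Lemma \ref{swindle}. For the second we may therefore ignore finitely many $n$. All constants below are independent of $n$. For $0\le l\le R$, let $B_{n,l}$ and $B_{n,l}'$ be the range and the kernel of $p_{\tilde G}$ on
\[\Big(\sum_{x\in\tilde G}\oplus\,\ell_1^r(E_{\mathbf a_n(x,l/R)})\Big)_1.\]

We first show that $B_{n,R}\simeq\ell_1^{M_n}(B_n)$. The cyclic shift $\sigma$ of $\ell_1^{M_n}$ is a product of two isometric involutions $\sigma_1\sigma_2$. Each $\sigma_j$ is joined to the identity by the path $\frac12(1+\sigma_j)+\frac12e^{\pi iv}(1-\sigma_j)$. Hence there is a path $J(v)$, $v\in\R$, with $J(v+1)=J(v)\sigma$, such that $J$ and $J^{-1}$ are bounded and Lipschitz with absolute constants. Define
\[\mathcal J\delta_x=\delta_{x\bmod R}\otimes J(x_1/R)e_1\qquad(x\in\tilde G).\]
On each fibre over $G$ this map is a value of $J$, and it preserves the positions $\mathbf a_n(x,1)$. So it induces a uniform isomorphism of the corresponding sums. The Lipschitz bound gives $\|\mathcal Jp_{\tilde G}\mathcal J^{-1}-p_G\otimes1\|=O(1/R)$. Close idempotents of bounded norm have uniformly isomorphic ranges, which proves the assertion.

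Next let $V_n=(\sum_{l<R}\oplus(B_{n,l}\oplus B_{n,l}'))_1$. By \eqref{near}, the identity is a uniform isomorphism from $B_{n,l+1}$ to $B_{n,l}$. Therefore
\[B_{n,R}\oplus V_n\simeq B_{n,0}\oplus V_n.\]
The space $V_n$ is uniformly isomorphic to an $\ell_1$-sum of $rM_nR^5$ spaces $E_{\bk}$ with $\bk\in S_n$. The space $B_{n,0}$ is cut out by a bounded scalar idempotent from $rM_nR^4$ copies of one such space. The tour of $S_n$ takes place at times $t\ge L_n/2-1$. So Lemma \ref{swindle} applies both to $(\sum_{n\in A}\oplus V_n)_1$ and to $(\sum_{n\in A}\oplus B_{n,0})_1$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let
\[\mathbb G=\prod_{n\ge n_0}\Z/M_n\Big/\bigoplus_{n\ge n_0}\Z/M_n.\]
For $g\in\mathbb G$, represented by integers $0\le m_n<M_n$, put
\[X_g=Z\oplus\Big(\sum_n\oplus\,\ell_1^{m_n}(B_n)\Big)_1.\]
This is the range of a tame idempotent on some $Z_\Lambda$, so it is isomorphic to a complemented subspace of $L_1$. By Lemmas \ref{swindle} and \ref{torsion}, its isomorphism class depends only on $g$, and $X_g\oplus X_h\simeq X_{g+h}$.

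By (a), (b) and additivity, the $n$-th index of this idempotent is $\pm m_n$, with a sign that does not depend on $g$. Place $X_g$ and $X_h$ in the disjoint union of their configurations. Proposition \ref{invariant} then shows that $X_g\simeq X_h$ implies $g=h$.

Regarded as real spaces, the $X_g$ are isomorphic to complemented subspaces of real $L_1$. A real isomorphism $X_g\simeq X_h$ complexifies to $X_g\oplus\overline{X_g}\simeq X_h\oplus\overline{X_h}$. The operators $\Psi_i$ are real, so $\overline{X_g}$ is isomorphic to the range of the conjugate idempotent. By (b) that idempotent has the same indices, and hence $2g=2h$. Over either field, then, the classes of the $X_g$ form a group $\mathbb G/H$ with $2H=0$.

It remains to embed the given group in $\mathbb G/H$. Let $\mathbb D\subset\mathbb G$ consist of the classes of those $(m_n)$ for which every positive integer divides all but finitely many $m_n$. This subgroup is divisible. For each prime $p$ it has $\mathfrak c$ elements of order $p$, of the form $(a_nM_n/p)$. It has torsion-free rank $\mathfrak c$: use the sequences $((j_n-1)!\,1_A(n))$, with $A$ in an almost disjoint family of size $\mathfrak c$.

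The image of $\mathbb D$ in $\mathbb G/H$ is divisible, and has the same torsion-free rank and the same $p$-ranks for odd $p$. Its $2$-rank is also $\mathfrak c$, because $\mathbb D[4]/(\mathbb D\cap H)$ maps onto $\mathbb D[2]$, where $\mathbb D[k]$ denotes the $k$-torsion. So this image is a direct sum of $\mathfrak c$ copies of $\mathbb Q\oplus\mathbb Q/\Z$. It therefore contains every abelian group of cardinality at most $\mathfrak c$.
\end{proof}

\end{document}
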